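\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\spec}{\operatorname{Spec}}
\newcommand{\proj}{\operatorname{Proj}}
\newcommand{\ord}{\operatorname{ord}}

\newtheorem{Teo}{Theorem}[section]
\newtheorem{Lemma}[Teo]{Lemma}
\newtheorem{Prop}[Teo]{Proposition}
\newtheorem{Cor}[Teo]{Corollary}
\newtheorem{Oss}[Teo]{Observation}
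\theoremstyle{definition}
\newtheorem{Def}[Teo]{Definition}
\newtheorem{Notation}[Teo]{Notation}
\newtheorem{EG}[Teo]{Example}

\begin{document}
\title{Moduli of varieties of general type with Weierstrass singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every dimension $d\ge 2$, we construct modular compactifications of the moduli of canonically polarized varieties whose boundary objects are allowed to be worse than semi-log canonical. They depend on a parameter $\epsilon\in[1,\infty]$, and $\epsilon=1$ gives the KSBA compactification. They are proper Deligne--Mumford stacks, except for an explicit set of volumes which contains no integer greater than $1$. For surfaces, as $\epsilon$ grows, pseudoelliptic components are traded for the singularities of non-minimal Weierstrass fibrations, starting from $E_{12}$, $E_{13}$ and $E_{14}$. These spaces are higher dimensional analogues of the moduli of pseudostable curves and of its successors in the Hassett--Keel program.
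\end{abstract}
\maketitle

\section{Introduction}

To compactify a moduli space one has to decide which singular objects count as limits. For curves, it has been known for a long time that the choice of Deligne and Mumford is one among many. Schubert \cite{Sch} showed that one can forbid elliptic tails and allow cusps. Tacnodes and ramphoid cusps were added in \cite{HH} and \cite{AFSW}, and Smyth began a classification of such choices in \cite{Smy}. These spaces are the subject of the Hassett--Keel program, which relates $\overline{M}_g$ to its GIT models. Continuing along the series of double points $A_r$ is difficult: see \cite{Fed} for hyperelliptic curves, and \cite{GMP} for obstructions in general.

In higher dimensions the role of stable curves is played by the stable varieties of Koll\'ar, Shepherd-Barron and Alexeev \cite{KSB,Kol}. One gets further compactifications by marking a divisor and changing its coefficients. For Weierstrass fibrations this was worked out by Ascher--Bejleri \cite{AB} and Inchiostro \cite{Inc}, after La Nave \cite{LN}; the general theory is in \cite{ABIP,MZ}. All the objects in these spaces are semi-log canonical (slc). Worse singularities occur in GIT quotients for particular families, such as Miranda's \cite{Mir}. But, to our knowledge, not even an analogue of Schubert's space has been constructed for arbitrary surfaces of general type.

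Our starting point is \cite[Theorem 1.2]{Inc}. The troublesome components in a stable limit of Weierstrass fibrations are the \emph{pseudoelliptic} ones, and Inchiostro shows that they disappear when the section has small weight. Pseudoelliptic components also occur in limits of surfaces which have neither a fibration nor a marked divisor, for instance surfaces in $\bP^3$. We show that they behave like the elliptic tails of stable curves.

We describe the case of surfaces first. A \emph{Weierstrass point of order $\ell$} is a singularity
$$y^2=x^3+a(t)x+b(t),\qquad \ell=\min\big(\tfrac14\ord a,\tfrac16\ord b\big)<\infty .$$
It is slc exactly when $\ell\le1$. The orders greater than $1$ are $\frac76,\frac54,\frac43,\frac32,\dots$, and we call them \emph{walls}. The first three give Arnold's singularities $E_{12}$, $E_{13}$ and $E_{14}$. A \emph{tail of degree $\ell$} is a pseudoelliptic component which compactifies
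$$y^2=x^3+A(t)x+B(t),\qquad \ell=\max\big(\tfrac14\deg A,\tfrac16\deg B\big),$$
and is attached to the other components along its curve at infinity. In dimension $d$ the cusp $y^2=x^3$ is replaced by $x_1^2+x_2^3+x_3^7+x_4^{43}+\cdots$, following Alexeev \cite{Ale}; see Section \ref{sec:local}.

A variety $X$ with ample canonical divisor is \emph{$\epsilon$-stable} if:
\begin{itemize}
\item it is slc outside finitely many Weierstrass points, of order at most $\epsilon$;
\item the log canonical divisor of its slc modification is nef, and is big on every component;
\item it has no tails of degree at most $\epsilon$.
\end{itemize}
Let $N=2\cdot3\cdot7\cdots$ be the product of the first $d$ exponents above, and put
$$V(\ell):=\frac{(\ell-1)^d}{\ell^{\,d-1}N^{d-2}}.$$
This is the volume of a tail of degree $\ell$. We will assume that the volume $v=K_X^d$ satisfies
\begin{equation}\tag{$*$}\label{star}
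v\neq 2V(\ell)\quad\text{for every wall }\ell\le\epsilon .
\end{equation}
The condition holds for all $\epsilon$ if $v$ is an integer and $(d,v)\ne(2,1)$, by Observation \ref{oss:numbers}.

\begin{Teo}[Theorems \ref{teo:open} and \ref{teo:proper}]\label{teo:main}
Let $d\ge2$, $v\in\bQ_{>0}$ and $\epsilon\in[1,\infty]$. The $\epsilon$-stable varieties of dimension $d$ and volume $v$ form an algebraic stack, in which the normal stable varieties form an open substack. If \eqref{star} holds, the closure $\Mbar^{\epsilon}_{d,v}$ of this substack is a proper Deligne--Mumford stack.
\end{Teo}

For $\epsilon=1$ this is the closure of the normal locus in the KSBA moduli stack. At the other end, for $d=2$ and $K^2\geq 2$, we get a compactification of Gieseker's moduli space with no pseudoelliptic tails at all. Every double point $y^2=f(x,t)$, where $f$ has multiplicity three and is not a cube, is then an allowed singularity. Unlike what happens with tacnodes on curves, no positive dimensional automorphism group appears.

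The passage from a singularity to a tail is local stable reduction. It was studied for curves in \cite{Has}, and for unimodal surface singularities in \cite{GPSZ,LSS}. Theorem \ref{teo:main} needs the opposite passage, for an \emph{arbitrary} smoothing of a variety with a tail. There the tail need not be $\bQ$-Cartier, and it cannot always be contracted as it stands.

\begin{Teo}[Theorem \ref{teo:contract} and Corollary \ref{cor:unique}]\label{teo:intro:contract}
Let $\cX\to B$ be a family of stable varieties over a smooth curve, with normal generic fiber. After a small modification of $\cX$, any tail of degree $\ell$ of the special fiber can be contracted to a Weierstrass point of order $\ell$. This operation can be iterated. If \eqref{star} holds, contracting tails of degree at most $\epsilon$ in any order, until there are none, gives the unique $\epsilon$-stable limit.
\end{Teo}

The main point is Lemma \ref{lemma:lift}, which implies that the small modification does not change the tail. Uniqueness rests on the fact that, when $d\ge2$, a tail is attached along an irreducible divisor. For curves this fails already for tacnodes.

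Finally, we check that every wall matters, and we return to Weierstrass fibrations. Contracting the section of a general Weierstrass fibration of height $h\ge3$ over $\bP^1$ gives a stable surface of volume $(h-2)^2/h$. The KSBA limits of these surfaces are described in \cite{BFH}.

\begin{Teo}[Propositions \ref{prop:hyp} and \ref{prop:miranda}]\label{teo:intro:examples}
For every $d\ge2$ and every wall $\ell$, there are limits of smooth hypersurfaces in $\bP^{d+1}$ which are $\epsilon$-stable if and only if $\epsilon\ge\ell$. For $d=2$, $v=(h-2)^2/h$ and $\epsilon$ just below $h/2$, the stack $\Mbar^\epsilon_{2,v}$ contains all the GIT stable Weierstrass fibrations of Miranda, with the section contracted.
\end{Teo}

The form of the stability condition is borrowed from the theory of quasimaps \cite{CKM}, where base points of length at most $\epsilon$ replace rational tails of degree at most $\epsilon$. We do not prove that the coarse space of $\Mbar^\epsilon_{d,v}$ is projective, and we do not identify it with a log canonical model of the KSBA space. So the analogy with the Hassett--Keel program concerns only its modular side.

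Section \ref{sec:background} lists the results we use on stable varieties. Section \ref{sec:local} introduces Weierstrass points, tails and $\epsilon$-stability. In Section \ref{sec:degenerations} we exchange points and tails in one parameter families, and in Section \ref{sec:unique} we compare two limits of the same family. Theorem \ref{teo:main} is proved in Section \ref{sec:moduli}. Section \ref{sec:examples} contains Theorem \ref{teo:intro:examples}, and an example showing that \eqref{star} cannot be dropped.

The ground field is $\bC$. The definitions apply verbatim over any algebraically closed extension.

\section{Background on stable varieties}\label{sec:background}

This section has two parts: one on families, and one on the minimal model program. Our terminology is that of \cite{KM,Kol}.

\subsection{Families}
A scheme is \emph{demi-normal} if it is $S_2$ and at worst nodal in codimension one. A connected demi-normal scheme is connected in codimension one. A flat family $X\to S$ with demi-normal fibers satisfies \emph{Koll\'ar's condition} if all the reflexive powers $\omega_{X/S}^{[m]}$ are flat and commute with base change.

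\begin{Notation}\label{not:N}
Fix $d$ and $v$. Let $\cN$ be the stack of flat projective families satisfying Koll\'ar's condition, whose geometric fibers are connected, demi-normal and of pure dimension $d$, with $K$ an ample $\bQ$-Cartier divisor of volume $v$.
\end{Notation}

The stack $\cN$ is algebraic and locally of finite type, with affine diagonal (\cite[Section 5]{AH}, \cite[Chapter 9]{Kol}). The locus where a fixed multiple of $K$ is Cartier and very ample, with no higher cohomology and with a fixed Hilbert polynomial, is open and of finite type. In the total space of a family, the points where the fiber is slc form an open set. The slc members of $\cN$ are the \emph{stable} varieties. They are bounded \cite{HMX}, and they form a proper Deligne--Mumford stack \cite{Kol}.

Let $(\cX,\cD)$ be a pair, flat over a smooth curve or a DVR, with $K_\cX+\cD$ $\bQ$-Cartier. By adjunction and its inversion, the special fiber $(X_0,D_0)$ is slc at a point if and only if $(\cX,\cD+X_0)$ is. This condition is preserved by base change, and when $\cD=0$ it implies Koll\'ar's condition \cite[Chapter 2]{Kol}.

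\begin{Notation}
From now on $B$ is a smooth affine curve, $0\in B$ is a point, and $\pi$ is an equation for it. We shrink $B$ around $0$ when convenient.
\end{Notation}

\subsection{Minimal model program}
We will use the following statements.

\begin{Teo}\label{teo:tools}\leavevmode
\begin{enumerate}
\item \cite[Theorem 1.1]{HX}. Let $(\cX,\cD)\to B$ be projective, with $(\cX,\cD+X_b)$ lc for every $b$. Suppose $K_\cX+\cD$ is nef over $B$ and ample over $B\smallsetminus0$. Then it is semiample, and its ample model is the unique family of stable pairs extending the one over $B\smallsetminus 0$.
\item \cite[Theorem 8.1]{Fuj}. Let $\cX\to B$ be projective, with $\cX$ normal and $K_\cX$ $\bQ$-Cartier. If $M$ is Cartier, $M-K_\cX$ is ample and $\mathcal{J}$ is the non-lc ideal of $\cX$, then $H^1(\mathcal{J}\otimes\cO(M))=0$. In particular $H^1(\cO(M))=0$ if the non-lc locus is finite.
\item \cite[Theorem 9.1]{Fuj}. A union of lc centers of an lc pair is seminormal.
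\item \cite[Theorem 13.1]{Fuj}. If $(X,\Delta)$ is projective and lc, $L$ is a nef $\bQ$-Cartier divisor and $2L-(K_X+\Delta)$ is ample, then $L$ is semiample.
\item (Zariski--Fujita, \cite[Remark 2.1.32]{Laz}). A line bundle with finite base locus on a projective variety is semiample. By compactifying, the same holds for a variety projective over $B$.
\end{enumerate}
\end{Teo}

\section{Weierstrass points and tails}\label{sec:local}

Here we define the singularities we allow and the components we forbid, and then the stability condition.

\begin{Notation}
Let $s_1=2$ and $s_{j+1}=s_1\cdots s_j+1$ be Sylvester's sequence. Put
$$N:=s_1\cdots s_d,\qquad q_j:=N/s_j,\qquad \Phi:=x_1^{s_1}+\dots+x_d^{s_d}.$$
Then $\sum q_j=N-1$ and $\gcd(q_1,\dots,q_d)=1$. Let $\Lambda$ be the set of multi-indices $I=(i_1,\dots,i_d)$ with $0\le i_j\le s_j-2$, and put $w_I:=N-\sum i_jq_j$. The $s_j$ are pairwise coprime, so $w_I\neq0$. Let $\Lambda^+:=\{I\in\Lambda:w_I>0\}$. A \emph{wall} is a rational number $\ell>1$ with $\ell w_I\in\bZ$ for some $I\in\Lambda^+$. The walls form a discrete set.

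Given a rational $\ell>0$, we always write $\ell=n/e$ in lowest terms, and $c:=n-e$. We give a variable $t$ the weight $e$, and $x_j$ the weight $nq_j$.
\end{Notation}

For $d=2$ the monomials $x^I$ are $x_2$ and $1$, with $w_I=4$ and $6$.

\subsection{Weierstrass points}

\begin{Def}\label{def:point}
A \emph{leading form of order $\ell$} is a polynomial
$$G=\Phi+\sum_{I\in\Lambda^+,\ \ell w_I\in\bZ}\gamma_I\,t^{\ell w_I}x^I$$
with the constants $\gamma_I$ not all zero. It is homogeneous of weight $nN$. A point $p\in X$ is a \emph{Weierstrass point of order $\ell$} if
$$\widehat\cO_{X,p}\cong\bC[[t,x]]/(G+\text{terms of higher weight}).$$
\end{Def}

A leading form is $x_1^2$ plus a monic cubic in $x_2$ which does not involve $x_1$. So it is irreducible, and $\widehat\cO_{X,p}$ is a domain. Truncating $t$ and the $x_j$ at a high order does not change the weight filtration, so we may take them algebraic. Let $\rho:\widetilde X\to X$ be the weighted blow-up of $p$. Its exceptional divisor is the integral hypersurface
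$$E=\{G=0\}\subseteq\bP(e,nq_1,\dots,nq_d).$$

For a hypersurface $\Phi+\sum_{I\in\Lambda}a_I(t)x^I=0$, we define the \emph{order at $t_0$} to be
$$\min_{I\in\Lambda^+}\ \ord_{t_0}(a_I)/w_I .$$
If it is finite and positive, then $(t_0,0)$ is a Weierstrass point of that order.

The hypersurfaces in (1) and (4) below, and the study of their singularities, come from \cite{Ale}. We include a proof of what we need.

\begin{Lemma}\label{lemma:point}\leavevmode
\begin{enumerate}
\item If the constants $\gamma_I$ are not all zero, $\{\Phi+\sum_{I\in\Lambda^+}\gamma_Ix^I=0\}\subseteq\bA^d$ is slc.
\item If $G$ is a leading form, the cone $\{G=0\}\subseteq\bA^{d+1}$ is slc away from the origin.
\item For a Weierstrass point of order $\ell$, the divisor $E$ is $\bQ$-Cartier, $(\widetilde X,E)$ is slc along $E$, and
$$K_{\widetilde X}+E=\rho^*K_X-cE.$$
The point is slc if and only if $\ell\le1$.
\item Let $A_I(t)$, for $I\in\Lambda^+$, be polynomials which are not all zero. The non-slc points of $\{\Phi+\sum A_I(t)x^I=0\}$ are the points $(t_0,0)$ such that the order at $t_0$ is greater than $1$.
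\end{enumerate}
\end{Lemma}
\begin{proof}
We show that each statement implies the next one, and that (4) for $d$ implies (1) for $d+1$. The induction starts from (4) for $d=1$, which is clear for the curves $x_1^2+A(t)=0$.

$(1)\Rightarrow(2)$. The fibers of the cone over $t\ne0$ are slc by (1). The fiber over $t=0$ is smooth away from the origin. Now apply inversion of adjunction.

$(2)\Rightarrow(3)$. Let $f$ be the equation of $X$. Then $\widetilde X$ is the quotient by $\bG_m$ of
$$\{u^{-nN}f(u^et,u^{nq_1}x_1,\dots,u^{nq_d}x_d)=0\}\smallsetminus\{t=x=0\}.$$
The Cartier divisor $u=0$ is the punctured cone, so by inversion of adjunction it forms an slc pair with this hypersurface. The stabilizers are finite. They are trivial in codimension one, since $\gcd(e,nq_1,\dots,nq_d)=1$. Hence $(\widetilde X,E)$ is slc along $E$. The log discrepancy of $E$ is $e+n\sum q_j-nN=-c$. Thus $\rho^*K_X=K_{\widetilde X}+(1+c)E$, which gives the last claim.

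$(3)\Rightarrow(4)$. If the order at $t_0$ is zero, the fiber over $t_0$ is slc by (1), and we use inversion of adjunction. Otherwise that fiber is $\{\Phi=0\}$, which is smooth away from $x=0$. At $x=0$ we use (3).

Finally, write $t=x_{d+1}$, so that $s_{d+1}=N+1$. A hypersurface as in (1) in $d+1$ variables involves the monomials $x^It^i$ with $i\le N-1$ and $i/(N+1)<w_I/N$. So it has the form in (4), where $A_0=t^{N+1}+(\text{terms of degree}\le N-1)$ and $\deg A_I\le w_I$ for $I\ne0$. Suppose the order at $t_0$ is greater than $1$. Then $A_I=0$ for $I\ne0$, and $A_0=(t-t_0)^{N+1}$. This forces $t_0=0$, so all the constants $\gamma$ vanish, which was excluded.
\end{proof}

From the weights we get $(-E)^{d-1}\cdot E=1/(en^{d-1}N^{d-2})$. Therefore
\begin{equation}\label{eq:numbers}
\delta(\ell):=(K_{\widetilde X}+E)^{d-1}\cdot E=\frac{c^{\,d-1}}{e\,n^{d-1}N^{d-2}},\qquad
K_X^d-(K_{\widetilde X}+E)^d=c\,\delta(\ell)=V(\ell),
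\end{equation}
where in the second formula $X$ is projective.

\begin{Oss}\label{oss:numbers}
The function $\delta$ is injective on rational numbers $\ell>1$. The number $2V(\ell)$ is an integer only for $d=2$ and $\ell=2$, and then it equals $1$.
\end{Oss}
\begin{proof}
The fraction $N^{d-2}\delta(\ell)=c^{d-1}/\big(e(e+c)^{d-1}\big)$ is in lowest terms. So it determines $c$, and then $e$. If $2V(\ell)$ is an integer, then $en^{d-1}$ divides $2$.
\end{proof}

If $\ell>1$, then $K_{\widetilde X}+E$ is $\rho$-ample. So on normalizations $\rho$ is the log canonical modification, which is unique. It follows that $\widetilde X$, $\delta(\ell)$ and $\ell$ depend only on the singularity, and not on the coordinates. From now on, ``the Weierstrass points of $X$'' are those of order greater than $1$.

\subsection{Tails}

\begin{Def}\label{def:standard}
Let $\ell$ be a wall, and let $z$ be a variable of weight $1$. A \emph{standard tail of degree $\ell$} is a hypersurface
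$$T=\Big\{\Psi:=\Phi+\sum_{I\in\Lambda^+}A_I(z,t)\,x^I=0\Big\}\subseteq\bP(1,e,nq_1,\dots,nq_d),$$
where the $A_I$ are homogeneous of weight $nw_I$ and are not all divisible by $z$. We put
$$E:=\{z=0\},\qquad U:=T\smallsetminus E,\qquad S:=\bC[z,t,x]/(\Psi).$$
\end{Def}

Note that $\Psi|_{z=0}$ is a leading form of order $\ell$. For $d=2$, the pencil $(t:z^e)$ exhibits $T$ as an elliptic surface with its section contracted, and $E$ as a twisted pseudofiber.

\begin{Lemma}\label{lemma:tail}
Let $T$ be a standard tail of degree $\ell$.
\begin{enumerate}
\item The pair $(T,E)$ is slc along $E$. We have $K_T+E\sim cE$ and $(K_T+E)^d=V(\ell)$.
\item For every $i\in\bZ$ the sheaf $\cO_T(iE)$ is Cohen--Macaulay, $H^0(\cO_T(iE))=S_i$ and $H^1(\cO_T(iE))=0$.
\item At the points of $T$ of codimension at most two, the Cartier index of $E$ is prime to $c$.
\item The non-slc points of $T$ are Weierstrass points, and their orders satisfy $\sum\ell_i\le\ell$.
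\item Suppose every $\ell_i<\ell$. Let $\widetilde T$ be the weighted blow-up of these points, with exceptional divisors $E_i$. Then $L:=K_{\widetilde T}+E+\sum E_i$ is nef and big.
\end{enumerate}
\end{Lemma}
\begin{proof}
The variety $T$ is the quotient of $\spec S\smallsetminus\{0\}$ by an action of $\bG_m$ which is free in codimension one, and $z=0$ cuts out a punctured cone as in Lemma \ref{lemma:point}(2). Inversion of adjunction and the adjunction formula give (1). The ring $S$ is Cohen--Macaulay of dimension $d+1\ge3$, which gives (2).

Where $t\neq0$, the divisor $eE$ is Cartier. Where all the $x_j$ are nonzero, $nE$ is Cartier, because some Laurent monomial in the $x_j$ has weight $n$. The remaining points of $E$ have codimension at least three in $T$. As $e$ and $n$ are prime to $c$, we get (3).

Some $A_I(1,t)$ has degree exactly $\ell w_I$, so (4) follows from Lemma \ref{lemma:point}(4).

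For (5), put $F:=eE$ and $\ell_i=n_i/e_i$. Let $\Pi_i$ be the proper transform of the divisor $\{t=t_iz^e\}$ through the $i$-th point. Then $\Pi_i\sim F-e_iE_i$, and
$$L\sim_\bQ(\ell-1)F-\sum(\ell_i-1)e_iE_i\sim_\bQ\Big(\ell-1-\sum(\ell_i-1)\Big)F+\sum(\ell_i-1)\Pi_i .$$
The last coefficient of $F$ is positive: use (4) if there are at least two points, and $\ell_1<\ell$ if there is one. So $L$ is big, and it is nonnegative on every curve which lies in no $\Pi_i$. Let $P_i:=nE-n_iE_i$. The monomials $x_j^{s_j}$ are sections of $NP_i$ with no common zero on $\Pi_i$, so $P_i$ is nef on $\Pi_i$. As $\Pi_i$ misses $E_j$ for $j\neq i$, we have
$$L|_{\Pi_i}\sim_\bQ\Big(\big(1-\tfrac1{\ell_i}\big)P_i+\big(\tfrac{\ell}{\ell_i}-1\big)F\Big)\Big|_{\Pi_i},$$
and this is nef.
\end{proof}

\begin{Oss}\label{oss:centered}
Suppose some $A_J(1,t)$ has degree $\ell w_J$ and no term of degree $\ell w_J-1$. Suppose also that $\Psi$ involves $z$. Then every $\ell_i<\ell$.
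\end{Oss}
\begin{proof}
If the order at $t_1$ is $\ell$, every nonzero $A_I(1,t)$ is a constant times $(t-t_1)^{\ell w_I}$. The assumption on $A_J$ gives $t_1=0$, so $\Psi$ does not involve $z$.
\end{proof}

\subsection{The stability condition}
We allow a boundary in the next definition only because it is needed in the proof of Theorem \ref{teo:open}.

\begin{Def}\label{def:stable}
Let $X$ be connected, projective and demi-normal of pure dimension $d$. Let $D$ be a reduced boundary, possibly zero, with $K_X+D$ ample.

The pair is \emph{admissible} if it is slc outside finitely many Weierstrass points of $X\smallsetminus D$, and moreover
$$L_X:=K_{\widetilde X}+D+\sum E_i$$
is nef, and is big on every irreducible component. Here $\rho:\widetilde X\to X$ is the weighted blow-up of these points, and the $E_i$ are its exceptional divisors.

A \emph{tail of degree $\ell$} is a finite, non-surjective morphism $\phi:T\to X$ from a standard tail of degree $\ell$, which restricts to an open embedding $U\to X\smallsetminus D$.

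We say that $X$, with $D=0$, is \emph{$\epsilon$-stable} if it is admissible, its Weierstrass points have order at most $\epsilon$, and it has no tails of degree at most $\epsilon$.
\end{Def}

The $1$-stable varieties are the stable ones. An irreducible variety has no tails, so a normal stable variety is $\epsilon$-stable for every $\epsilon$.

\begin{Oss}\label{oss:attached}
Let $\phi:T\to X$ be a tail, with $D=0$, and let $X'$ be the union of the components other than $\phi(T)$. Then $\phi(T)\cap X'=\phi(E)$, and this set contains no Weierstrass point. The morphism $\phi$ is a closed embedding over the points of $X$ of codimension at most one, and $\phi^*K_X=K_T+E$.
\end{Oss}
\begin{proof}
The open set $\phi(U)$ misses $X'$, and $X$ is connected in codimension one. Since $E$ is irreducible, $\phi(E)\subseteq X'$. So at the generic point of $\phi(E)$ the variety $X$ is a node, with one branch on $T$ and one on $X'$. A Weierstrass point lies on only one component.
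\end{proof}

\section{One parameter degenerations}\label{sec:degenerations}

In the first subsection we replace a Weierstrass point of a special fiber with a tail. In the second one we go in the other direction.

\subsection{From points to tails}

\begin{Lemma}\label{lemma:blowup}
Let $\cX$ be flat and of finite type over $R=\kappa[[\pi]]$, with $\kappa$ algebraically closed. Let $p\in X_0$ be a Weierstrass point of order $\ell>1$. Then one of the following holds.
\begin{enumerate}
\item[(a)] There is a section through $p$ along which both fibers have a Weierstrass point of order $\ell$. A weighted blow-up of the section induces the weighted blow-up on both fibers.
\item[(b)] After a finite base change, there is a weighted blow-up $\cX^1\to\cX$ of $p$ whose special fiber is the reduced union $\widetilde X_0\cup T$, glued along $E$. Here $\widetilde X_0$ is the weighted blow-up of $X_0$ at $p$, and $T$ is a standard tail of degree $\ell$ whose points have order less than $\ell$. The special fiber is slc along $E$.
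\end{enumerate}
In both cases the exceptional divisor and the canonical divisor are $\bQ$-Cartier over $p$.
\end{Lemma}
\begin{proof}
The section $t=0$ of $X_0$ is semi-quasihomogeneous with principal part $\Phi$. By Arnold's normal form it is isomorphic to $\Phi+\sum_{w_I<0}\gamma_Ix^I=0$, and the monomials $x^I$, $I\in\Lambda$, give a versal deformation of it \cite[\S\S8, 12]{AGV}. Viewing $\cX$ as a deformation over $R[[t]]$, we get
$$\widehat\cO_{\cX,p}\cong R[[t,x]]\Big/\Big(\Phi+\sum_{I\in\Lambda}a_I(t)x^I\Big),\qquad a_I=\sum_i a_{I,i}t^i,$$
with $a_{I,0}\in(\pi)$ for $I\in\Lambda^+$. The $a_I$ with $I\in\Lambda^+$ do not all vanish modulo $\pi$. Otherwise $X_0$ would fail to be slc along the curve $x=0$, since $\sum q_j<N$. The order of a non-slc point is intrinsic, so the reduction of this equation has order $\ell$ at $t=0$.

Choose $J\in\Lambda^+$ with $a_{J,\ell w_J}$ a unit. By Hensel's lemma we can translate $t$ by an element of $(\pi)$ so that $a_{J,\ell w_J-1}=0$. Let
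$$\tau:=\min\Big\{\frac{\ord_\pi a_{I,i}}{\ell w_I-i}\ :\ I\in\Lambda^+,\ i<\ell w_I\Big\}\in\bQ_{>0}\cup\{\infty\}.$$
If $\tau=\infty$, the equation is a leading form with coefficients in $R$ plus terms of higher weight. This is case (a), for the section $t=x=0$.

Otherwise, after a base change $\tau=ke$ with $k$ a positive integer. Give $\pi$, $t$ and $x_j$ the weights $1$, $ke$ and $knq_j$. The part of lowest weight of the equation is $\Psi(\pi^k,t,x)$, where $\Psi$ defines a standard tail $T$ of degree $\ell$. So $T$ is the exceptional divisor of the weighted blow-up $\cX^1$, and Observation \ref{oss:centered} applies to it.

As in Lemma \ref{lemma:point}, $\cX^1$ is the quotient by $\bG_m$ of a hypersurface, on which $\pi=u\pi'$. The action has finite stabilizers and is free in codimension one. The reduced divisors $u=0$ and $\pi'=0$ give $T$ and $\widetilde X_0$, and they meet in the punctured cone over $E$. Applying inversion of adjunction twice, $(\cX^1,X_0^1)$ is slc along $E$. Hence so is $X^1_0$.
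\end{proof}

Let $(\cX,\cD)$ be flat and projective over $R$, with $K_\cX+\cD$ $\bQ$-Cartier and with admissible special fiber. Apply (b) repeatedly to the Weierstrass points where (a) fails. The orders of the new points decrease inside a discrete set, so the process stops. Then blow up the sections given by (a), and let $\cE$ be the sum of their exceptional divisors. We call the result $\widehat\cX\to\cX$ a \emph{resolution}.

\begin{Cor}\label{cor:resolution}
The pair $(\widehat\cX,\cD+\cE+\widehat X_0)$ is slc. The divisor $K_{\widehat\cX}+\cD+\cE$ is relatively nef, and it is big on every component of $\widehat X_0$. The geometric generic fiber of $\cX$ is admissible. If the Weierstrass points of $X_0$ have order at most $\epsilon$, so do those of the generic fiber.
\end{Cor}
\begin{proof}
The special fiber has no Weierstrass points left, which gives the first claim. The divisor restricts to $L_{X_0}$ on $\widetilde X_0$, and to the divisors of Lemma \ref{lemma:tail}(5) on the other components. This gives the second claim.

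It follows that the generic fiber $X_\eta$ is slc away from the sections, and that the divisor restricts to $L_{X_\eta}$. This is nef. Its volume on a component is a nonempty sum of volumes of components of $\widehat X_0$, so it is positive. The orders do not increase at any step.
\end{proof}

\subsection{From tails to points}

\begin{Def}\label{def:degeneration}
A \emph{degeneration} is a flat projective morphism $(\cX,\cD)\to B$, with $\cX$ normal, $\cD$ reduced and horizontal, and $K_\cX+\cD$ relatively ample, such that the special fiber is admissible and the other fibers are stable pairs.
\end{Def}

So $(\cX,\cD+X_0)$ is lc outside the Weierstrass points of $X_0$, where $\cX$ is a hypersurface. Degenerations are preserved by finite base change. When $\cD=0$ they satisfy Koll\'ar's condition.

For the rest of this section, $\cX$ is a degeneration with $\cD=0$, and $\phi:T\to X_0$ is a tail of degree $\ell$. We also write $T$ for the prime divisor $\phi(T)$ of $\cX$, so that $X_0=T+X'$. Since $\cX$ is normal, at the generic point of $E$ it has a formal equation
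$$uz=\pi^k,\qquad \operatorname{div}(u)=kT,\qquad \operatorname{div}(z)=kX',$$
for some integer $k\ge1$. So for every $j\in\bZ$ the rule $g\mapsto(\pi^jg)|_T$ gives an exact sequence
\begin{equation}\label{eq:rj}
0\to\cO_\cX((j-1)T)\to\cO_\cX(jT)\xrightarrow{\ r_j\ }M_j:=\phi_*\cO_T(-\lceil j/k\rceil E).
\end{equation}
The map $r_j$ is surjective on $U$ and at the generic point of $E$.

\begin{Lemma}\label{lemma:lift}
The map $r_j$ is surjective for every $j\ge1$.
\end{Lemma}
\begin{proof}
\textbf{Step 1: points of codimension two.} Let $\xi\in\phi(E)$ have codimension two in $X_0$. Near $\xi$, replace $\cX$ with the index one cover of $K_\cX$, and $T$ with the corresponding cyclic cover $\spec_T\bigoplus_i\cO_T(icE)$. Taking invariants is exact, so it is enough to prove surjectivity on the cover. The cover is \'etale at the points of $X_0$ of codimension at most one, so $k$ does not change. We also pass to the strict henselization at a point over $\xi$.

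Now $(\cX,X_0)$ is lc, $X_0$ is a local Gorenstein surface, and $T$ is Cohen--Macaulay. The divisor $cE$ is Cartier, so $E$ is Cartier by Lemma \ref{lemma:tail}(3).

The scheme $T$ is a disjoint union of local schemes. Let $T_a$ be one of them, let $Z\subseteq X_0$ be its image, and let $Y$ be the union of the other components of $X_0$. The map $T_a\to Z$ is an isomorphism outside the closed point, and $Z$ is seminormal by Theorem \ref{teo:tools}(3). Hence $T_a\cong Z$, and $Z$ is Cohen--Macaulay. Since $Y$ is linked to $Z$ in the Gorenstein scheme $X_0$, it is Cohen--Macaulay too \cite[Proposition 1.3]{PS}.

Let $z_a$ be an equation of $E$ in $Z$. We claim that for $1\le h\le k$ there is a function
$$f\in\cO_\cX(-hY)\quad\text{with}\quad f|_Z=z_a .$$
The function which equals $z_a$ on $Z$ and $0$ on $Y$ is regular in codimension one on $X_0$, so it is regular. Any lift of it to $\cX$ works for $h=1$.

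Suppose $f$ works for some $h<k$, and consider the rational function $g:=(f/\pi^h)|_Y$. It is regular away from $Z$. At a generic point of $E$ we have $\cO_\cX(-hY)=(z,\pi^h)$, and $z/\pi^h=\pi^{k-h}/u$ restricts to zero on $Y$. So $g$ is regular there as well. As $Y$ is $S_2$, the function $g$ is regular, and it lifts to $\tilde g\in\cO_\cX$. Then $f-\pi^h\tilde g$ works for $h+1$. This proves the claim.

Take $f$ for $h=k$, and let $i=\lceil j/k\rceil$. Then $f^i/\pi^j$ is a section of $\cO_\cX(jT)$. Its image under $r_j$ is $z_a^i$ on $T_a$, and zero on the other connected components of $T$. Since $\cO_\cX\to\cO_{T_a}$ is surjective for every $a$, these images generate $M_j$.

\textbf{Step 2: points of higher codimension.} We prove by induction on $j$ that $r_j$ is surjective, and that $\cO_\cX(jT)$ has depth at least $3$ at the points of codimension at least three in $X_0$. The statement on depth holds for $j=0$, because $X_0$ is $S_2$.

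Suppose the cokernel of $r_j$ is nonzero, and let $\xi$ be a generic point of its support. By Step 1, $\xi$ has codimension at least three in $X_0$. We have $H^0_\xi(M_j)=0$ and $H^1_\xi(\cO_\cX(jT))=0$. So there are injections
$$(\operatorname{coker}r_j)_\xi\hookrightarrow H^1_\xi(\operatorname{im}r_j)\hookrightarrow H^2_\xi\big(\cO_\cX((j-1)T)\big)=0,$$
a contradiction. Hence $r_j$ is surjective. The sheaf $M_j$ is Cohen--Macaulay, so \eqref{eq:rj} gives the statement on depth for $j$.
\end{proof}

\begin{Teo}\label{teo:contract}
There are birational morphisms $\cX\xleftarrow{\ \alpha\ }\cX^+\xrightarrow{\ \beta\ }\cX^\flat$, which are isomorphisms over $B\smallsetminus0$, such that:
\begin{enumerate}
\item $\alpha$ is small, and the proper transform $T^+$ of the tail is isomorphic to the standard tail $T$;
\item $\beta$ contracts $T^+$ to a Weierstrass point of $X_0^\flat$ of order $\ell$, and is an isomorphism elsewhere;
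\item $\cX^\flat$ is a degeneration, and its other Weierstrass points are those of $X_0$ outside the tail;
\item if $m\ge2$ and $mK_\cX$ is Cartier and globally generated, then so is $mK_{\cX^\flat}$.
\end{enumerate}
\end{Teo}
\begin{proof}
\textbf{Step 1: the small modification.} Let $\cA:=\bigoplus_{j\ge0}\cO_\cX(jT)$. By Lemma \ref{lemma:lift}, the quotient of $\cA$ by the element $1\in\cO_\cX(T)$ of degree one is $\cO_\cX\oplus\bigoplus_{j\ge1}M_j$. Since $E$ is $\bQ$-Cartier on $T$, this quotient is finitely generated, and its $\proj$ is $T$. Hence $\cA$ is finitely generated.

Put $\cX^+:=\proj_\cX\cA$. By \cite[Lemma 6.2]{KM}, $\cX^+$ is normal, $\alpha$ is small, and $T^+$ is $\bQ$-Cartier and $\alpha$-ample. We have just seen that $T^+\cong T$. The sequences \eqref{eq:rj} form an exact sequence of graded modules in positive degrees. Its twists give exact sequences on $\cX^+$
\begin{equation}\label{eq:plus}
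0\to\cO_{\cX^+}((j-1)T^+)\to\cO_{\cX^+}(jT^+)\to\cO_T(-\lceil j/k\rceil E)\to0\qquad(j\in\bZ).
\end{equation}
In particular $T^+|_{T^+}\sim_\bQ-\frac1kE$. Moreover $K_{\cX^+}=\alpha^*K_\cX$, and $\alpha$ is an isomorphism outside $\phi(E)$.

\textbf{Step 2: the contraction.} Let $L:=K_{\cX^+}+ckT^+$, and take any $m$ as in (4). By Theorem \ref{teo:tools}(2) we have $H^1(\cO_\cX(mK_\cX))=0$. Twist \eqref{eq:rj} by $mK_\cX$. By Lemmas \ref{lemma:lift} and \ref{lemma:tail}(2), induction on $j$ gives $H^1(\cO_\cX(mK_\cX+jT))=0$ for all $j\ge0$. Hence
$$H^0\big(\cO_\cX(mK_\cX+mckT)\big)\to H^0(\cO_T)$$
is surjective. A lift of $1$ gives a member of $|mL|$ which meets $T^+$ in no point of codimension at most one in $T^+$. This member is $\bQ$-Cartier, so it is disjoint from $T^+$. On the other hand $\alpha^*|mK_\cX|+mckT^+$ has no base points outside $T^+$. So $mL$ is Cartier and globally generated.

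Let $\beta:\cX^+\to\cX^\flat$ be the ample model of $L$. It contracts $T^+$ to a point $p$. A complete curve not contained in $T^+$ has nonnegative degree on both $K_{\cX^+}$ and $T^+$. If the first degree is zero, the curve is $\alpha$-exceptional, so the second one is positive. Hence $\beta$ is an isomorphism outside $T^+$. It follows that $L=\beta^*K_{\cX^\flat}$, that $K_{\cX^\flat}$ is ample, and that (4) holds.

\textbf{Step 3: the singularity.} The divisor $-T^+$ is $\beta$-ample, so $R^1\beta_*\cO(-jT^+)=0$ for $j\gg0$. By \eqref{eq:plus}, Lemma \ref{lemma:tail}(2) and descending induction, the same holds for all $j\ge0$. So the ideals $I_j:=\beta_*\cO(-jT^+)$ satisfy
$$\bigoplus_{j\ge0}I_j/I_{j+1}\cong\bigoplus_{j\ge0}H^0\big(\cO_T(\lfloor j/k\rfloor E)\big)\cong\bC[\pi,t,x]/\big(\Psi(\pi^k,t,x)\big),$$
where $\pi$, $t$ and $x_i$ have degrees $1$, $ke$ and $knq_i$. The algebra $\bigoplus I_j$ is finitely generated, with $\proj$ equal to $\cX^+$. So the $I_j$ define the adic topology at $p$. Lifting the generators, we find
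$$\widehat\cO_{\cX^\flat,p}\cong\bC[[\pi,t,x]]/\big(\Psi(\pi^k,t,x)+\text{terms of higher weight}\big),$$
and $\beta$ is the weighted blow-up. Setting $\pi=0$ proves (2). It also shows that the proper transform of $X_0^\flat$ in $\cX^+$ is its weighted blow-up at $p$.

\textbf{Step 4: admissibility.} The morphism $\alpha$ is crepant, and by Observation \ref{oss:attached} it is an isomorphism near the Weierstrass points of $X_0$. So $(\cX^\flat,X_0^\flat)$ is lc outside $p$ and the points listed in (3). By Step 3 and adjunction, $\alpha$ induces a morphism $\widetilde X{}^\flat_0\to\widetilde X_0$ which pulls $L_{X_0}$ back to $L_{X_0^\flat}$. It maps each component birationally onto a component. Hence $X_0^\flat$ is admissible.
\end{proof}

\begin{Cor}\label{cor:existence}
After a finite base change, a family of normal stable varieties over $B\smallsetminus0$ extends to a degeneration with $\epsilon$-stable special fiber.
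\end{Cor}
\begin{proof}
The stable limit is a degeneration with no Weierstrass points. As long as there is a tail of degree at most $\epsilon$, apply Theorem \ref{teo:contract}. Each step removes one component of the special fiber, and all orders stay at most $\epsilon$.
\end{proof}

\section{Uniqueness of the limit}\label{sec:unique}

We now compare two degenerations of one family, by locating their components inside the stable limit.

\begin{Notation}
For a normal model $\cX\to B$ with reduced special fiber, $\Sigma(\cX)$ is the set of components of $X_0$, viewed as valuations of the function field.
\end{Notation}

Suppose two degenerations agree over $B\smallsetminus0$ and have the same $\Sigma$. Then they are isomorphic in codimension one. As $K+\cD$ is ample on both, they are isomorphic.

\begin{Prop}\label{prop:compare}
Let $(\cX,\cD)$ and $(\cX',\cD')$ be degenerations which agree over $B\smallsetminus0$. Suppose that the Weierstrass points of $X_0$ have order at most $\epsilon$, and that $X_0'$ has no tails of degree at most $\epsilon$. Suppose also that either $\cD\neq0$ or the volume of the fibers satisfies \eqref{star}. Then $\Sigma(\cX')\subseteq\Sigma(\cX)$.
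\end{Prop}
\begin{proof}
We may make a finite base change. Take resolutions
$$\widehat\cX=\cX^s\to\dots\to\cX^1\to\cX^0=\cX\qquad\text{and}\qquad\widehat\cX'\to\cX'.$$
The generic fiber is lc, so only case (b) of Lemma \ref{lemma:blowup} occurs. These are blow-ups of closed points, so they are defined over $B$. By Corollary \ref{cor:resolution} and Theorem \ref{teo:tools}(1), both resolutions map to the same stable family $\cY$, and neither map contracts a component. So both maps are small, and they are isomorphisms over the points of $\cY$ of codimension at most two. In particular $\Sigma(\cX')\subseteq\Sigma(\cY)=\Sigma(\widehat\cX)$.

Suppose the statement fails. Let $i$ be the largest index such that the exceptional divisor $T$ of $\cX^i\to\cX^{i-1}$ belongs to $\Sigma(\cX')$, and put $\cZ:=\cX^i$. Then $\Sigma(\cX')\subseteq\Sigma(\cZ)$. The divisor $T\subseteq\cZ$ is a standard tail of some degree $\ell\le\epsilon$, disjoint from $\cD$. It meets exactly one other component $W$ of $Z_0$, and it does so along $E$.

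\textbf{Case 1: $W\in\Sigma(\cX')$.} The morphism $\widehat\cX\to\cZ$ is an isomorphism outside finitely many points of $\cZ$. Pushing sections forward, we see that a multiple of $K_\cZ+\cD$ has finite base locus. By Theorem \ref{teo:tools}(5), $m(K_\cZ+\cD)$ is globally generated for $m$ divisible enough.

Let $\cZ^\circ\subseteq\cZ$ be the complement of the components of $Z_0$ other than $T$ and $W$. It contains $T$. Regularity of a pluricanonical form is checked on divisors, so
$$H^0\big(\cZ,m(K_\cZ+\cD)\big)\subseteq H^0\big(\cX',m(K_{\cX'}+\cD')\big)\subseteq H^0\big(\cZ^\circ,m(K_\cZ+\cD)\big).$$
Thus the middle space has no base points on $\cZ^\circ$. It defines a birational morphism $g:\cZ^\circ\to\cX'$ with $g^*(K_{\cX'}+\cD')=K_\cZ+\cD$.

The restriction $g|_T$ is finite, since $K_T+E$ is ample. The set $U$ is open in $Z_0$, so $g$ is quasi-finite along $U$. By Zariski's main theorem, $g$ is an open embedding near $U$. Finally $g(T)\ne X_0'$, because $W\in\Sigma(\cX')$. So $g|_T$ is a tail of $X_0'$ of degree $\ell$, contrary to our assumption.

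\textbf{Case 2: $W\notin\Sigma(\cX')$.} The later blow-ups do not touch $E$, and $K+\cD$ has degree $\delta(\ell)>0$ on it. So $E$ maps birationally to a subvariety of $\cY$ of codimension two. This lifts to a subvariety $E'\subseteq\widehat\cX'$ of the same degree, along which $T$ and $W$ meet.

Now $W$ lies over a Weierstrass point $p'\in X_0'$, of some order $\ell'$, while $T$ is not exceptional over $\cX'$. The fiber of $\widehat\cX'$ over $p'$ meets the non-exceptional components only along the exceptional divisor of the weighted blow-up of $X_0'$ at $p'$. Hence $E'$ is that divisor, and $\delta(\ell')=\delta(\ell)$. By Observation \ref{oss:numbers}, $\ell'=\ell$.

Consider the graph whose vertices are the components of $Y_0$, and whose edges are the prime divisors of $Y_0$ lying on two components. It is connected. Let $\Gamma$ be the set consisting of $T$ and the components lying over points of $T\subseteq\cZ$. Let $\Gamma'$ be the set of components lying over $p'$. The only edge leaving $\Gamma$ is $E$, and the same is true of $\Gamma'$. Moreover $T\in\Gamma\smallsetminus\Gamma'$ and $W\in\Gamma'\smallsetminus\Gamma$. Removing one edge from a connected graph leaves at most two connected pieces. So $\Gamma$ and $\Gamma'$ partition the vertices.

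No component in $\Gamma$ meets the boundary in $\widehat\cX$, and no component in $\Gamma'$ meets it in $\widehat\cX'$. A nonzero boundary would meet $Y_0$ in a divisor, so $\cD=0$. By \eqref{eq:numbers} and Lemma \ref{lemma:tail}(1), the volumes of the components in $\Gamma$ add up to $V(\ell)$, and those in $\Gamma'$ add up to $V(\ell')$. Thus $v=2V(\ell)$, which contradicts \eqref{star}.
\end{proof}

Applying the proposition in both directions, we get the following.

\begin{Cor}\label{cor:unique}
Assume \eqref{star}. Let $\cX$ and $\cX'$ be degenerations with $\epsilon$-stable special fibers. Then every isomorphism between them over $B\smallsetminus0$ extends over $B$.\qed
\end{Cor}

With Theorem \ref{teo:contract} and the proof of Corollary \ref{cor:existence}, this gives Theorem \ref{teo:intro:contract}.

\section{Construction of the moduli space}\label{sec:moduli}

It remains to show that $\epsilon$-stability is open and bounded. We treat the two properties in turn.

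\subsection{Openness}
We first check that a tail can be deformed while the other components stay fixed.

\begin{Lemma}\label{lemma:deform}
Suppose $X\in\cN$ has a tail of degree $\ell$. Then $X$ deforms in $\cN$ to varieties with a tail of degree $\ell$ for which $U$ is smooth.
\end{Lemma}
\begin{proof}
Let $Q:=\bigoplus_{m\ge0}H^0(\omega_X^{[m]})$. By Observation \ref{oss:attached}, restriction to the tail gives a finite homomorphism from $Q$ to the Veronese ring $S^{(c)}$. An element of the ideal $J:=(zS)^{(c)}$ extends by zero to a section on $X$, since this can be checked in codimension one. So $J$ is also an ideal of $Q$, and $Q=Q/J\times_{(S/z)^{(c)}}S^{(c)}$. Put
$$S_\lambda:=\bC[\lambda][z,t,x]/(\Psi-\lambda z^{nN}),\qquad Q_\lambda:=(Q/J)[\lambda]\times_{(S/z)^{(c)}[\lambda]}S_\lambda^{(c)}.$$
The graded ring $Q_\lambda$ is finitely generated \cite[Tag 00IT]{Stacks}. It is an extension of $(Q/J)[\lambda]$ by $(zS_\lambda)^{(c)}$, so it is flat over $\bC[\lambda]$ and its fiber at $0$ is $Q$.

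Hence $\proj Q_\lambda$ is a flat deformation of $X$, with flat sheaves $\cO(m)$ extending $\omega_X^{[m]}$. Near $\lambda=0$ the fibers are demi-normal, and these sheaves are $S_2$ on them. The sheaf $\cO(1)$ agrees with the relative dualizing sheaf in codimension one on each fiber. Indeed, both are glued along $E$ from the log canonical sheaves of the two sides, and the residue on $E$ does not depend on $\lambda$. So near $\lambda=0$ we have a family in $\cN$. Its fibers have a tail with affine part $\{\Psi(1,t,x)=\lambda\}$, which is smooth for general $\lambda$.
\end{proof}

\begin{Teo}\label{teo:open}
For all $v$ and $\epsilon$, the $\epsilon$-stable varieties form an open substack of $\cN$.
\end{Teo}
\begin{proof}
We work on a chart of $\cN$ of finite type.

\textbf{Step 1: the conditions on singularities and positivity.} Let $\cN^\epsilon$ be the set of points whose geometric fiber is admissible, with all orders at most $\epsilon$. It is stable under generization, by Corollary \ref{cor:resolution}. To see that it is open, it is enough to show that it contains a dense open subset of the closure of each of its points.

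Let $X$ be such a geometric fiber. Write $L_X=\rho^*K_X-C$, with $C=\sum c_iE_i$. Since $L_X$ is nef and $-C$ is $\rho$-ample, $L_X+\theta C$ is ample for $0<\theta<1$. Take $\theta$ small and $\Delta:=\sum E_i-\theta C$. Then $(\widetilde X,\Delta)$ is slc, and $2L_X-(K_{\widetilde X}+\Delta)=L_X+\theta C$. By Theorem \ref{teo:tools}(4), $L_X$ is semiample on the normalization. The Weierstrass points, their coordinates, the weighted blow-up and the sections generating a multiple of $L_X$ all spread out, after a generically finite base change. So does the property of being slc elsewhere. Hence $\cN^\epsilon$ is open.

\textbf{Step 2: reduction to a family of tails.} Let $P\subseteq\cN^\epsilon$ be the set of points with a tail of degree at most $\epsilon$, and let $P^\circ$ be the subset where such a tail has $U$ smooth. Only finitely many degrees occur, since $V(\ell)<v$. The standard tails of a given degree form a family of finite type. The graphs of the morphisms $\phi$ are bounded, since $\phi^*K_X=cE$. So $P$ and $P^\circ$ are constructible. By Lemma \ref{lemma:deform}, they have the same closure.

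Suppose $P$ is not closed. Then there is a family $\cX\to B$ in $\cN^\epsilon$, with $X_0$ $\epsilon$-stable, whose generic fiber has a tail $T_\eta$ of degree $\ell\le\epsilon$ with $U_\eta$ smooth. After a base change, this tail is defined over the function field of $B$. Note that $T_\eta$ is normal. We construct two degenerations of $(T_\eta,E_\eta)$.

\textbf{Step 3: the first degeneration.} Let $\nu:\cT\to\cX$ be the normalization of the component containing the tail, and let $\cD$ be the conductor. Then $\cD$ is the closure of $E_\eta$, we have $\nu^*K_\cX=K_\cT+\cD$, and $\nu$ is an open embedding outside $\cD$. The local ring of $\cX$ at a Weierstrass point of $X_0$ is a domain. So such a point is not on $\nu(\cD)$, which lies on two components.

Away from the Weierstrass points, $(\cX,X_0)$ is slc near $X_0$, so $(\cT,\cD+T_0)$ is lc. The divisor $L_{T_0}$ is the pull-back of $L_{X_0}$ by a finite morphism. Hence $(\cT,\cD)$ is a degeneration. Its special fiber has no tails of degree at most $\epsilon$, since composing one with $\nu$ would give a tail of $X_0$.

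\textbf{Step 4: the second degeneration.} We change coordinates in the equation of $T_\eta$, making base changes as needed. A substitution $x_j\mapsto\mu^{q_j}x_j$ multiplies $A_I$ by $\mu^{-w_I}$. So we can make the coefficients of $\Psi|_{z=0}$ regular at $0$, with the one in some $A_J$ a unit. A substitution $t\mapsto t+\mu z^e$ then removes the term of $A_J$ of degree $\ell w_J-1$ in $t$. The equation still involves $z$, because $U_\eta$ is smooth. Rescaling $z$, we make the coefficients of all the terms involving $z$ regular at $0$, and one of them a unit.

We obtain a family $(\cT',\cD')\to B$ of standard tails of degree $\ell$. By Observation \ref{oss:centered} and Lemma \ref{lemma:tail}, it is a degeneration whose Weierstrass points have order less than $\ell$.

Since $\cD\neq0$, Proposition \ref{prop:compare} gives $\Sigma(\cT)\subseteq\Sigma(\cT')$. The second set has one element, so $\cT\cong\cT'$. Thus $T_0$ is a standard tail of degree $\ell$. The map $T_0\to X_0$ is not surjective, since $\cX$ has another component and $X_0$ is reduced. So it is a tail of $X_0$, a contradiction.
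\end{proof}

\subsection{Boundedness and properness}

\begin{Def}
Let $\cM^\circ\subseteq\cN$ be the open substack of normal stable varieties. We define $\Mbar^\epsilon_{d,v}$ to be its scheme-theoretic closure in the stack of $\epsilon$-stable varieties.
\end{Def}

After shrinking $B$, a morphism $B\to\Mbar^\epsilon_{d,v}$ whose generic point lies in $\cM^\circ$ is the same thing as a degeneration with $\epsilon$-stable special fiber. Every closed point of $\Mbar^\epsilon_{d,v}$ is the special fiber of such a degeneration.

\begin{Teo}\label{teo:proper}
If \eqref{star} holds, $\Mbar^\epsilon_{d,v}$ is a proper Deligne--Mumford stack.
\end{Teo}
\begin{proof}
We first show that it is of finite type. Choose $m\ge2$ such that, on all stable varieties of dimension $d$ and volume $v$, the divisor $mK$ is Cartier and very ample with no higher cohomology. Its Hilbert polynomial lies in a finite set.

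Let $X$ be a closed point of $\Mbar^\epsilon_{d,v}$. By Corollary \ref{cor:unique}, it is obtained from a stable limit by applying Theorem \ref{teo:contract} several times. By part (4) of that theorem, $mK_X$ is Cartier and globally generated. Its Hilbert polynomial lies in the same finite set, by flatness.

Choosing $d+1$ general sections gives a finite morphism $g:X\to\bP^d$ of degree $m^dv$. For a general linear subspace $\Pi\subseteq\bP^d$ of any dimension, $g^{-1}(\Pi)$ is reduced and has at most $m^dv$ components. So $h^0(g_*\cO_X|_\Pi)\le m^dv$. By Kleiman's criterion \cite[Theorem 1.7.8]{HL}, the sheaves $g_*\cO_X$ form a bounded family. Hence they are all $r$-regular for a fixed $r\ge0$. Then $(r+1)mK_X$ is very ample with no higher cohomology. So $\Mbar^\epsilon_{d,v}$ lies in an open substack of $\cN$ of finite type.

The valuative criteria can now be checked on curves whose generic point lies in the dense open substack $\cM^\circ$. By Corollary \ref{cor:unique} the diagonal is proper. It is also affine, so it is finite. In characteristic zero this means that the stack is separated and Deligne--Mumford. By Corollary \ref{cor:existence} it is proper.
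\end{proof}

\section{Hypersurfaces and Weierstrass fibrations}\label{sec:examples}

We end with two families of examples. The first shows that the moduli problem changes at every wall.

\begin{Prop}\label{prop:hyp}
Let $X\subseteq\bP^{d+1}$ be an integral hypersurface of degree $r$, which is slc outside Weierstrass points of orders $\ell_i>1$. Suppose $\sum(\ell_i-1)<r-d-2$. Then $X$ is $\epsilon$-stable if and only if $\epsilon\ge\ell_i$ for all $i$. For every wall $\ell$ and every $r>\ell N$, there is such an $X$ with a single singular point, of order $\ell$.
\end{Prop}
\begin{proof}
Let $H$ be the pull-back of the hyperplane class to $\widetilde X$. A function vanishing at the $i$-th point has weight at least $e_i$. So the hyperplanes through that point show that $H-e_iE_i$ is nonnegative on curves not contained in $E_i$. It is ample on $E_i$, so it is nef. Therefore
$$L_X\sim_\bQ\Big(r-d-2-\sum(\ell_i-1)\Big)H+\sum(\ell_i-1)(H-e_iE_i)$$
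is nef and big. As $X$ is irreducible, it has no tails.

For the last claim, take a leading form $G$ of order $\ell$. Its ordinary degree is at most $\ell N$. Add a general form of ordinary degree $r$ in $t$ and $x$; all its terms have weight at least $re>nN$. The projective closure has a Weierstrass point of order $\ell$ at the origin, and it is smooth elsewhere by Bertini's theorem. The required inequality holds because $r>\ell N>\ell+d+1$.
\end{proof}

Now let $d=2$ and $h\ge3$. Given binary forms $a$ and $b$ of degrees $4h$ and $6h$, not both zero, consider
$$X_{a,b}:=\{y^2=x^3+a(t_0,t_1)x+b(t_0,t_1)\}\subseteq\bP(1,1,2h,3h).$$
This is a Weierstrass fibration of height $h$, with its section contracted to a point of type $\frac1h(1,1)$. If $F$ is the class of $\cO(1)$, then $K\sim(h-2)F$ and $F^2=1/h$. So
$$v=(h-2)^2/h=2V(h/2).$$
The function $V$ is increasing, so \eqref{star} holds exactly for $\epsilon<h/2$. By \cite{Mir}, the pair $(a,b)$ is GIT stable if and only if its order is less than $h/2$ at every point of $\bP^1$.

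\begin{Prop}\label{prop:miranda}
Suppose $\epsilon<h/2$, and suppose there is no wall strictly between $\epsilon$ and $h/2$. If $(a,b)$ is GIT stable, then $X_{a,b}$ is a point of $\Mbar^\epsilon_{2,v}$.
\end{Prop}
\begin{proof}
The orders $\ell_i$ of the Weierstrass points are at most $\epsilon$, and $\sum\ell_i\le h$. With the notation in the proof of Lemma \ref{lemma:tail},
\begin{equation}\label{eq:miranda}
L_X\sim_\bQ\Big(h-2-\sum(\ell_i-1)\Big)F+\sum(\ell_i-1)\Pi_i,\qquad L_X\cdot\Pi_i=\frac1{\ell_i}-\frac2h .
\end{equation}
The coefficient of $F$ is positive: use $\sum\ell_i\le h$ if there are at least three points, and $\ell_i<h/2$ otherwise. So $L_X$ is nef and big. The surface is irreducible, hence $\epsilon$-stable. It is a limit of the normal stable surfaces given by general $(a,b)$.
\end{proof}

\begin{EG}
For $\epsilon=h/2$ the stack $\Mbar^\epsilon_{2,v}$ is not separated. Take $a=0$ and
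$$b=(t_0^{3h}+\pi^{6h}t_1^{3h})(t_0^{3h}+t_1^{3h}),\qquad b'=(t_0^{3h}+t_1^{3h})(\pi^{6h}t_0^{3h}+t_1^{3h}).$$
Each of the two special fibers has one Weierstrass point, of order $h/2$. By \eqref{eq:miranda}, both are $\epsilon$-stable. The substitution $(t_0,x,y)\mapsto(\pi^2t_0,\pi^{2h}x,\pi^{3h}y)$ identifies the two families over $B\smallsetminus0$. It contracts a special fiber to a point, so it does not extend to an isomorphism. Thus \eqref{star} cannot be dropped from Theorem \ref{teo:main}. In this family it fails at the order where Miranda's strictly semistable points appear.
\end{EG}

\begin{thebibliography}{Stacks}

\bibitem[AH]{AH} D. Abramovich and B. Hassett, \emph{Stable varieties with a twist}, in: Classification of algebraic varieties, EMS, 2011, 1--38.

\bibitem[Ale]{Ale} V. Alexeev, \emph{A tower of complete moduli spaces of Calabi--Yau $n$-folds}, arXiv:2511.16562.

\bibitem[AFSW]{AFSW} J. Alper, M. Fedorchuk, D. I. Smyth and F. van der Wyck, \emph{Second flip in the Hassett--Keel program: a local description}, Compos. Math. 153 (2017).

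\bibitem[AGV]{AGV} V. I. Arnold, S. M. Gusein-Zade and A. N. Varchenko, \emph{Singularities of differentiable maps, Vol. I}, Birkh\"auser, 1985.

\bibitem[AB]{AB} K. Ascher and D. Bejleri, \emph{Moduli of weighted stable elliptic surfaces and invariance of log plurigenera}, Proc. Lond. Math. Soc. 122 (2021).

\bibitem[ABIP]{ABIP} K. Ascher, D. Bejleri, G. Inchiostro and Z. Patakfalvi, \emph{Wall crossing for moduli of stable log pairs}, Ann. of Math. 198 (2023).

\bibitem[BFH+]{BFH} D. Bejleri, J. Foster, A. Fernandez Herrero, G. Inchiostro, S. Makarova and J. Zhao, \emph{Moduli of elliptic surfaces of Kodaira dimension one fibered over rational curves}, arXiv:2407.05539.

\bibitem[CKM]{CKM} I. Ciocan-Fontanine, B. Kim and D. Maulik, \emph{Stable quasimaps to GIT quotients}, J. Geom. Phys. 75 (2014).

\bibitem[Fed]{Fed} M. Fedorchuk, \emph{Moduli spaces of hyperelliptic curves with A and D singularities}, Math. Z. 276 (2014).

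\bibitem[Fuj]{Fuj} O. Fujino, \emph{Fundamental theorems for the log minimal model program}, Publ. Res. Inst. Math. Sci. 47 (2011).

\bibitem[GPSZ]{GPSZ} P. Gallardo, G. Pearlstein, L. Schaffler and Z. Zhang, \emph{Unimodal singularities and boundary divisors in the KSBA moduli of a class of Horikawa surfaces}, arXiv:2209.08877.

\bibitem[GMP]{GMP} D. Gori, L. Modin and M. Pernice, \emph{Obstructions to the existence of good moduli spaces of $A_r$-stable curves}, arXiv:2607.12059.

\bibitem[HMX]{HMX} C. Hacon, J. McKernan and C. Xu, \emph{Boundedness of moduli of varieties of general type}, J. Eur. Math. Soc. 20 (2018).

\bibitem[HX]{HX} C. Hacon and C. Xu, \emph{Existence of log canonical closures}, Invent. Math. 192 (2013).

\bibitem[Has]{Has} B. Hassett, \emph{Local stable reduction of plane curve singularities}, J. Reine Angew. Math. 520 (2000).

\bibitem[HH]{HH} B. Hassett and D. Hyeon, \emph{Log minimal model program for the moduli space of stable curves: the first flip}, Ann. of Math. 177 (2013).

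\bibitem[HL]{HL} D. Huybrechts and M. Lehn, \emph{The geometry of moduli spaces of sheaves}, second edition, Cambridge Univ. Press, 2010.

\bibitem[Inc]{Inc} G. Inchiostro, \emph{Moduli of Weierstrass fibrations with marked section}, Adv. Math. 375 (2020); arXiv:1808.03539.

\bibitem[Kol]{Kol} J. Koll\'ar, \emph{Families of varieties of general type}, Cambridge Tracts in Math. 231, 2023.

\bibitem[KM]{KM} J. Koll\'ar and S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Tracts in Math. 134, 1998.

\bibitem[KSB]{KSB} J. Koll\'ar and N. Shepherd-Barron, \emph{Threefolds and deformations of surface singularities}, Invent. Math. 91 (1988).

\bibitem[LN]{LN} G. La Nave, \emph{Explicit stable models of elliptic surfaces with sections}, arXiv:math/0205035.

\bibitem[Laz]{Laz} R. Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.

\bibitem[LSS]{LSS} Y. Lee, E. Scattone and L. Schaffler, \emph{K3 tails in the KSBA moduli of Kunev surfaces}, arXiv:2611.17149.

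\bibitem[MZ]{MZ} F. Meng and Z. Zhuang, \emph{MMP for locally stable families and wall crossing for moduli of stable pairs}, arXiv:2311.01319.

\bibitem[Mir]{Mir} R. Miranda, \emph{The moduli of Weierstrass fibrations over $\bP^1$}, Math. Ann. 255 (1981).

\bibitem[PS]{PS} C. Peskine and L. Szpiro, \emph{Liaison des vari\'et\'es alg\'ebriques I}, Invent. Math. 26 (1974).

\bibitem[Sch]{Sch} D. Schubert, \emph{A new compactification of the moduli space of curves}, Compositio Math. 78 (1991).

\bibitem[Smy]{Smy} D. I. Smyth, \emph{Towards a classification of modular compactifications of $\mathcal{M}_{g,n}$}, Invent. Math. 192 (2013).

\bibitem[Stacks]{Stacks} The Stacks Project Authors, \emph{The Stacks Project}.

\end{thebibliography}
\end{document}
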